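\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Delocalization and quantum diffusion of random band matrices\\ in dimensions $d\ge3$: Nearly logarithmic band width}
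\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study complex Gaussian random band matrices of band width $W$ on $(\Z/L\Z)^d$, with $d\ge3$ and $N=L^d$. Suppose that $W^d\ge\log N\,(\log\log N)^8$. We prove that, with high probability, every bulk eigenvector satisfies $\|\psi\|_\infty^2\le2(\log N)^{12}/N$, the entrywise local semicircle law holds for $\im z\ge(\log N)^{12}/N$, and the resolvent spreads at the diffusive rate. Previous results in these dimensions require $W\ge L^\e$. Our condition is optimal for the local law up to the $\log\log N$ factor, since the law fails when $W^d=o(\log N)$. The proof follows the effective resistances of the network with conductances $|G_{xy}|^2$ along a flow with a feedback control, and it needs no diagrammatic expansion. We do not settle the delocalization conjecture for $W$ independent of $L$.
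\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Random band matrices}

A Wigner matrix couples all pairs of sites with equal strength, and its eigenvectors are spread over all sites. The Anderson model \cite{And} couples only neighboring sites, and its eigenvectors may be localized. Random band matrices lie between the two. They are indexed by the torus $\Z_L^d$ with $N=L^d$ sites, and the entry $h_{xy}$ has variance of order $W^{-d}$ when $|x-y|\lesssim W$ and much smaller variance otherwise. Bulk eigenvectors are expected to be delocalized above a critical band width $W_c$. The prediction is that $W_c\sim\sqrt L$ for $d=1$, that $W_c$ is a power of $\log L$ for $d=2$, and that $W_c$ is a constant for $d\ge3$; see \cite{FM,Bou}.

For $d=1$ the predicted exponent is established on both sides of the transition \cite{YY,ER,Dro}. For $d=2$, delocalization was proved for $W\ge L^\e$ in \cite{DYYY2}, and recently for $W\ge(\log N)^{1+\e}$ by Lai and Yang \cite{LY}.

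For $d\ge3$, polynomial lower bounds on the localization length go back to \cite{EK,EKYY}. Yang, Yau and Yin \cite{YYY1,YYY2} proved weak delocalization, a local law and quantum diffusion for $d\ge8$ and $W\ge L^\e$; see also \cite{XYYY} for $d\ge7$. Dubova, Yang, Yau and Yin \cite{DYYY3} proved delocalization, quantum unique ergodicity and universality for block profiles in all dimensions $d\ge3$, again for $W\ge L^\e$. To our knowledge this is the weakest known condition on $W$. An extension to $W\ge(\log N)^C$ is proposed as future work in \cite{LY}. For the Anderson model itself, a recent preprint \cite{OAI} claims absolutely continuous spectrum at fixed weak disorder in $d\ge3$; see also \cite{FV}.

In this paper we lower the condition on $W$, in every dimension $d\ge3$, to
\begin{equation}\label{band}
W^d\ge\log N\,(\log\log N)^8 .
\end{equation}

\subsection{Delocalization and local law}

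We write $|x-y|$ for the periodic $\ell^\infty$ distance, and assume $1\le W\le L$.

\begin{assumption}[Random band matrix]\label{assH}
The matrix $H=(h_{xy})_{x,y\in\Z_L^d}$ is Hermitian. Its entries are centered Gaussian variables, independent up to symmetry, with $\E|h_{xy}|^2=s_{xy}$ and $\E h_{xy}^2=0$ for $x\ne y$.
\end{assumption}

\begin{assumption}[Variance profile]\label{assS}
The matrix $S=(s_{xy})$ is symmetric and $\sum_ys_{xy}=1$. For a constant $c_S\in(0,1/4]$,
\[
s_{xy}\le c_S^{-1}W^{-d}(1+|x-y|/W)^{-d-3},
\]
and one of the following holds.
\begin{itemize}
\item[(a)] $s_{xy}\ge c_SW^{-d}$ whenever $|x-y|\le c_SW$.
\item[(b)] The torus is tiled by at least $2^d$ cubes of side $W$, and $s_{xy}\ge c_SW^{-d}$ whenever $x$ and $y$ lie in the same cube or in cubes sharing a face.
\end{itemize}
\end{assumption}

The profiles of \cite{YYY1} satisfy (a). The block profiles of \cite{DYYY3}, with couplings of order one, satisfy (b). Translation invariance is not required.

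Let $\lambda_k$ and $\psi_k$ be the eigenvalues and unit eigenvectors of $H$.

\begin{theorem}[Delocalization of bulk eigenvectors]\label{deloc}
Fix $d\ge3$ and $\kappa,D>0$. Suppose that Assumptions \ref{assH} and \ref{assS} and condition \eqref{band} hold. Then, for $N$ sufficiently large,
\[
\mathbb P\Big(\max_{k:\,|\lambda_k|\le2-\kappa}\|\psi_k\|_\infty^2\le\frac{2(\log N)^{12}}N\Big)\ge1-N^{-D}.
\]
\end{theorem}

In particular, no bulk eigenvector has localization length below $L^{1-c}$, for any fixed $c>0$. By comparison, \cite[Theorem 1.3]{YYY1} bounds the fraction of such eigenvectors and gives $\|\psi_k\|_\infty\le W^{1+\tau}/L$.

Theorem \ref{deloc} follows from an estimate on $G(z)=(H-z)^{-1}$. Let $m(z)$ be the solution of $m=-(z+m)^{-1}$ with $\im m>0$, and set
\[
\mathbf D:=\{z=E+\ii\eta:\ |E|\le2-\kappa,\ (\log N)^{12}/N\le\eta\le1\}.
\]

\begin{theorem}[Local law]\label{locallaw}
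Under the assumptions of Theorem \ref{deloc}, there is a constant $C$ such that, for $N$ sufficiently large and with probability at least $1-N^{-D}$, all $z\in\mathbf D$ satisfy
\[
\max_{x,y}|G_{xy}(z)-m(z)\delta_{xy}|\le C(\log\log N)^{7/2}\sqrt{\frac{\log N}{W^d}+\frac{\log N}{N\eta}} .
\]
The factor $(\log\log N)^{7/2}$ can be omitted if $W^d\ge(\log N)^5$.
\end{theorem}

The right-hand side tends to zero under \eqref{band}. The next statement shows that \eqref{band} can be weakened by at most its $\log\log N$ factor. A corresponding result for $d=2$, with a different threshold and a different mechanism, is proved in \cite{LY}.

\begin{proposition}[Failure of the local law]\label{fail}
Suppose that Assumptions \ref{assH} and \ref{assS} hold and $W^d=o(\log N)$. Then $\min_x|G_{xx}(E+\ii)|\to0$ in probability for every fixed $E$, whereas $m(E+\ii)\ne0$.
\end{proposition}

The conjecture for $d\ge3$ asserts delocalization for all $W\ge W_0$, and we do not prove it. Our argument needs the resolvent to be regular at every site. Proposition \ref{fail} shows that this is false for smaller $W$, where atypical regions would have to be treated separately.

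\subsection{Quantum diffusion}

Diffusion with constant $\mathcal D$ predicts that the Fourier transform of $|G_{xy}|^2$ in $x-y$ behaves like $\im m/(\eta+\mathcal DW^2|p|^2)$. We confirm the corresponding decrease from $p=0$ up to constant factors, without averaging over $H$.

\begin{theorem}[Quantum diffusion]\label{diffusion}
Suppose that the assumptions of Theorem \ref{deloc} hold with alternative (a). There is a constant $c>0$ such that, for $N$ sufficiently large and with probability at least $1-N^{-D}$,
\[
c\,\frac{W^2|p|^2}{\eta+W^2|p|^2}\le\frac\eta N\sum_{x,y}|G_{xy}(z)|^2\big(1-\cos p\cdot(x-y)\big)\le\frac1c\,\frac{W^2|p|^2}{\eta+W^2|p|^2}
\]
for all $z\in\mathbf D$ and $p\in(2\pi/L)\Z^d$ with $\eta+W^2|p|^2\le c$.
\end{theorem}

For $d\ge8$ and $W\ge L^\e$, the paper \cite{YYY1} also identifies the diffusion constant and gives the decay of $|G_{xy}|$ in $|x-y|$. We do not recover these two refinements.

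\subsection{The controlled flow}

We generate $H$ by a Brownian motion while lowering the imaginary part of the spectral parameter, as in \cite{SW,DY,YY}. The last part of the noise is a sum of independent GUE matrices on overlapping sets. Splitting off such a part of the profile is in the spirit of \cite{FYY}.

By Ward's identity, the averages of $|G_{xy}|^2$ over these sets define the Laplacian of an electrical network. The main drift of the flow preserves its effective resistances, apart from an explicit contact term. Every error vanishes on constants and is bounded by the Dirichlet form itself. This takes the place of the sum zero property of \cite{YYY1}. The resistance bound forces the rows of $G$ to spread out, and for $d\ge3$ this makes the fluctuations of $G$ summable in time.

With a deterministic spectral parameter, the remaining drift would accumulate over $\log N$ scales. We therefore let the spectral parameter depend on the position and follow the diagonal of $G$ with a delay.

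The closest work in method is \cite{OAI}. For the Anderson model it uses a self-consistent diagonal shift and carries three controls, which also appear here: the entrywise square of the resolvent, the fourth moments of its rows, and the inverse of the Ward Laplacian. Shifts and fourth moments of this kind appear earlier in \cite{BDH}. Random spectral parameters were used in \cite{SW}, operator norms of resolvent blocks in \cite{LY}, and effective resistances in the supersymmetric model of \cite{DSZ}. We use no result from these papers. Our only outside input, beyond standard facts, is the norm bound \eqref{BvH} from \cite{BvH}.

\medskip
Section \ref{sec2} defines the flow and states the key estimate, Theorem \ref{key}, which is proved in Section \ref{sec3}. Section \ref{sec4} derives the main results. Three auxiliary lemmas are proved in Appendix \ref{app}.

\section{The controlled flow and the Ward Laplacian}\label{sec2}

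We write $\ell:=\log N$. Constants $C,c$ may depend on $d,c_S,\kappa,D$, and $o(1)$ refers to $N\to\infty$, uniformly in $W$, $S$ and $z$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $N^{-D'}$, for a fixed $D'$ as large as needed. For a symmetric matrix $A$ we put $A(f):=\langle f,Af\rangle$. The symbol $\|\cdot\|$ denotes the operator or Euclidean norm.

\subsection{Definition of the flow}

\begin{lemma}[Covering]\label{cover}
There are an integer $n\asymp W^d$, constants $\theta_0,\lambda_*\in(0,1/2]$, and sets $B_a\subset\Z_L^d$, $a\in\Z_L^d$, with the following properties. Put
\[
\sB_{xa}:=n^{-1}\mathbf 1_{x\in B_a},\qquad S_1:=\sB\sB^\top,\qquad\Delta:=1-\sB^\top\sB .
\]
\begin{itemize}
\item[(i)] $|B_a|=n$, each site lies in exactly $n$ of the sets, and $|x-a|\le2W$ for $x\in B_a$.
\item[(ii)] $S\ge\theta_0S_1$ entrywise.
\item[(iii)] The kernel of $\Delta$ consists of the constants. For $\lambda\le\lambda_*$, the spectral projection $P_{(0,\lambda]}$ of $\Delta$ has entries bounded by $C\lambda^{d/2}/n$.
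\end{itemize}
\end{lemma}

Let $\Pi_X$ be the coordinate projection onto a set $X$, and let $\Pi_a:=\Pi_{B_a}$. For a vector $f$ we put $\hat f:=\diag(\sB f)=n^{-1}\sum_af_a\Pi_a$.

Fix $z=E+\ii\eta\in\mathbf D$, and let $m=m(z)$ and $\bar u:=\im m$. Then $c\le\bar u\le|m|\le1$. A small constant $\theta\le\theta_0/2$ will be chosen in Section \ref{structure}. Put $t_0:=1-\theta$ if $\eta<\theta$, and $t_0:=1$ otherwise. The matrix $S_0:=t_0^{-1}(S-(1-t_0)S_1)$ is doubly stochastic.

\begin{definition}[Controlled flow]
Let $H_t$ be the Hermitian Brownian motion with $H_0=0$ whose entries have variance rates $S_t=S_0$ for $t<t_0$ and $S_t=S_1$ for $t>t_0$. Define
\[
G_t:=(H_t-\hat\zeta_t)^{-1},\qquad\zeta_t:=z+(1-t)\mu_t,\qquad g_a:=n^{-1}\tr\Pi_aG_t,\qquad\rho_t:=\eta+(1-t)\bar u .
\]
Here the vector $\mu_t$ is identically $m$ for $t\le t_0$, and solves $\dot\mu=\bar u\rho^{-1}(g-\mu)$ for $t\ge t_0$.
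\end{definition}

Each $\mu_a$ is an average of $m$ and of earlier values of $g_a$. Hence $\Gamma:=\im\zeta\ge\eta$, and the flow is defined on all of $[0,1]$. We have $G_0=m$, and $G_1$ has the law of $G(z)$. We usually omit the index $t$. It\^o's formula gives
\begin{equation}\label{ito}
\dd G=-G\,\dd H\,G+G\cW G\,\dd t .
\end{equation}
For $t<t_0$, $\cW$ is diagonal with $\cW_{xx}=\sum_y(S_0)_{xy}(G_{yy}-m)$. For $t>t_0$,
\begin{equation}\label{defw}
\cW=\hat w,\qquad w:=g+\dot\zeta=\big(1+(1-t)\bar u/\rho\big)(g-\mu).
\end{equation}

For $t>t_0$ we can write $\dd H=n^{-1}\sum_{k,i}V_{k,i}\,\dd\beta_{k,i}$. Here $(V_{k,i})_i$ is an orthonormal basis of the Hermitian matrices on $\C^{B_k}$, and the $\beta_{k,i}$ are independent real Brownian motions. Thus $\tr(A\,\dd H)$ has variance rate
\begin{equation}\label{qv}
n^{-2}\sum_k\|\Pi_kA\Pi_k\|_{\HS}^2 .
\end{equation}

\subsection{The Ward Laplacian}

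Put $u:=\im g$ and $Q_{ab}:=n^{-2}\|\Pi_aG\Pi_b\|_{\HS}^2$. Ward's identity $\im G=G\hat\Gamma G^*=G^*\hat\Gamma G$ gives
\begin{equation}\label{ward}
u_a=\sum_bQ_{ab}\Gamma_b=\sum_bQ_{ba}\Gamma_b .
\end{equation}

\begin{definition}[Ward Laplacian]
Regarding $\Gamma$ and $u$ as diagonal matrices, let $\cL:=\Gamma u-\Gamma Q\Gamma$ and $\cE:=(\cL+\cL^\top)/2$.
\end{definition}

By \eqref{ward}, both $\cL$ and $\cL^\top$ annihilate constants, and
\[
\cE(f)=\frac12\sum_{a,b}\Gamma_a\Gamma_bQ_{ab}|f_a-f_b|^2 .
\]
Inverses of $\cL$, $\cE$ and $\Delta$ are always taken on the space $\mathbf 1^\perp$ of vectors with sum zero. On this space define
\[
\cR_t:=C_1\Delta^{-1}+(\bar u\rho_t)^{-1},
\]
with a constant $C_1$ to be chosen. Note that $\cR_t$ increases with $t$. We write $A=o(\cR)$ if $\|\cR^{-1/2}A\cR^{-1/2}\|=o(1)$. Finally, put
\[
\Lambda_t:=\max_{x,y}|(G_t)_{xy}-m\delta_{xy}|,\qquad\Psi^2:=\frac1n+\frac1{N\eta}.
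\]
Condition \eqref{band} gives $\ell\Psi^2=o(1)$.

\begin{theorem}\label{key}
Under the assumptions of Theorem \ref{deloc}, the constants $\theta$ and $C_1$ can be chosen so that, for each $z\in\mathbf D$, the following hold w.h.p.
\begin{itemize}
\item[(i)] $\Lambda_1\le C(\log\ell)^{7/2}\sqrt\ell\,\Psi$. If $n\ge\ell^4$, then $\Lambda_1\le C\sqrt\ell\,\Psi$.
\item[(ii)] If $\eta<\theta$, then on $\mathbf 1^\perp$ we have $\cE_{t_0}\ge C_1^{-1}\Delta$, $\cE_1\ge\frac12\cR_1^{-1}$, and
\begin{equation}\label{conserved}
\cL_1^{-1}=\cL_{t_0}^{-1}+\bar u^{-1}(\eta^{-1}-\rho_{t_0}^{-1})+o(\cR_1).
\end{equation}
\end{itemize}
\end{theorem}

\subsection{Two probabilistic tools}

The first tool is a variant of the matrix Freedman inequality \cite{Tro}.

\begin{lemma}[Matrix martingales]\label{mart}
Let $\dd M=\sum_eM_e\,\dd\beta_e$ be a martingale of $k\times k'$ matrices starting from $0$. Suppose that there are deterministic $\sigma_t,\varsigma_t$ such that all unit vectors $v,v'$ satisfy
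\[
\sum_e\|M_e^*v\|^2\le\sigma_t^2,\qquad\sum_e\|M_ev'\|^2\le\sigma_t^2,\qquad\sum_e|\langle v,M_ev'\rangle|^2\le\varsigma_t^2 .
\]
Then, with probability at least $1-e^{-y}$,
\[
\sup_{t\le t_1}\|M_t\|\le\Big(2\log(k+k')\int_0^{t_1}\sigma_t^2\,\dd t\Big)^{1/2}+\Big(2y\int_0^{t_1}\varsigma_t^2\,\dd t\Big)^{1/2}.
\]
\end{lemma}

We call $\sigma_t^2$ a bound on the \emph{variance rate}. One can always take $\varsigma=\sigma$. We apply the lemma with $y=C\ell$ to polynomially many martingales. After $t_0$ we take for $t_1$ each of the times at which $\log(\rho_{t_0}/\rho)$ is an integer, and also $t_1=1$. Let $t^+$ be the first such time after $t$. Then, w.h.p. and for all $t$,
\begin{equation}\label{mbound}
\|M_t\|\le C\Big(\ell\int^{t^+}\sigma^2\Big)^{1/2}.
\end{equation}
All deterministic bounds below change by at most a constant factor between $t$ and $t^+$.

\begin{lemma}[Commutators]\label{comm}
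The following hold w.h.p.
\begin{itemize}
\item[(i)] With $\phi_x:=\diag(|x-y|)_y$, we have $\|[\phi_x,H_t]\|\le CW$ for all $x$ and $t$.
\item[(ii)] Under alternative (a), $\|[H_{t_0},\hat f]\|_{\HS}^2\le C\Delta(f)$ for all real $f$.
\end{itemize}
\end{lemma}

\section{Proof of Theorem \ref{key}}\label{sec3}

\subsection{Main structure of the proof}\label{structure}

Step 1 treats $t\le t_0$, which suffices when $\eta\ge\theta$. For $\eta<\theta$ and $t\ge t_0$ we have $\rho\le2\theta\le1$. There we use the logarithmic time $r:=\log(\rho_{t_0}/\rho)\in[0,\ell]$, for which $\dd t=\bar u^{-1}\rho\,\dd r$, and the parameters
\[
\Phi:=\frac{\rho^{1/2}}n+\frac1{N\rho},\qquad\omega^2:=\frac{\rho^{1/4}}n+\frac1{N\rho}.
\]
They satisfy
\begin{equation}\label{params}
\int\Phi\,\dd r\le C\Psi^2,\qquad\int\omega\,\dd r\le C\Psi,\qquad\omega^4\le2\Psi^2\Phi .
\end{equation}
For $r'\le r$ we also have $\Phi(r')\le e^{(r-r')/2}\Phi(r)$ and $\omega(r')\le e^{(r-r')/4}\omega(r)$.

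We distinguish two cases.
\begin{itemize}
\item \emph{Case I: $n\ge\ell^4$.} Let $\mathcal X$ be the family of one-point sets.
\item \emph{Case II: $n<\ell^4$.} Let $\mathcal X$ be the family of the sets $B_a$. Here $\log n\asymp\log\ell$ and $N\eta\ge n^3$.
\end{itemize}
Define
\[
\sK_{xy}:=G_{xy}G_{yx},\qquad T^X_b:=\frac{\|\Pi_XG\Pi_b\|_{\HS}^2}{|X|\,n},\qquad\fm:=\max_{a,b}\|\Pi_aG\Pi_b\| .
\]
Let $\tau\in[t_0,1]$ be the first time at which one of the following inequalities fails to be strict, with $\tau=1$ if there is no such time.
\begin{itemize}
\item[(B1)] $\rho\|\sK\|\le\e_0$.
\item[(B2)] $\cE\ge(1+\e_0)^{-1}\cR^{-1}$ on $\mathbf 1^\perp$.
\item[(B3)] $\rho\|T^X\|^2\le C_T\Phi$ for all $X\in\mathcal X$, and the same with $G^\top$ in place of $G$.
\item[(B4)] $\|g-\mu\|_\infty\le C_\delta\sqrt\ell\,\omega$.
\item[(B5)] In Case I, $\Lambda\le\ell^{-5/4}$. In Case II, $\Lambda\le1$ and $\fm\le\fm_*:=C_{\fm}(\log n)^2$.
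\end{itemize}
We fix $\e_0$ so small that $\e:=2\e_0/\bar u\le24^{-d/2}12^{-4d}$ on $\mathbf D$. The other constants are chosen in the order $\theta,C_1,C_T,C_\delta,C_{\fm}$.

Step 1 shows that w.h.p. (B1)--(B5) are strict at $t_0$. Steps 2--6 show that w.h.p. they remain strict on $[t_0,\tau]$. By continuity, $\tau=1$ w.h.p. In Steps 2--6 all times lie in $[t_0,\tau]$, and all martingales are stopped at $\tau$.

Transposing $H_t$ leaves $\mu$ and $\tau$ unchanged and transposes $G$, $Q$ and $\cL$. Hence every estimate for rows also holds for columns.

We record the consequences of (B1)--(B5) on $[t_0,\tau]$. We have $\dd\mu/\dd r=g-\mu$ and $|w|\le2|g-\mu|$. So (B4) and \eqref{params} give
\begin{equation}\label{c1}
\int\|w\|_\infty\,\dd r\le C\sqrt\ell\,\Psi=o(1),\qquad\Gamma_a=(1+o(1))\rho,\qquad u_a=(1+o(1))\bar u .
\end{equation}
Ward's identity and $\Lambda\le1$ then give
\begin{equation}\label{c2}
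\|G\|\le\frac2\rho,\qquad GG^*,\,G^*G\le\frac2\rho\im G,\qquad\sum_y|G_{xy}|^2\le\frac4\rho,\qquad\|T^X\|_1\le\frac4\rho .
\end{equation}
A row of $Q$ is an average of vectors $T^X$ with $X\in\mathcal X$. Therefore
\begin{equation}\label{c3}
\sum_bQ_{ab}^2\le C_T\Phi/\rho,\qquad\sum_bQ_{ba}^2\le C_T\Phi/\rho .
\end{equation}
Finally, put $\nu=\nu'=4\ell^{-5/2}$ in Case I. Put $\nu=\fm_*^2/n^2$ and $\nu'=\fm_*^2/n$ in Case II. For $X\in\mathcal X$ or $X=B_a$, conditions (B5) and \eqref{band} give
\begin{equation}\label{c4}
\|\Pi_XG\Pi_b\|^2\le\nu|X|n,\qquad\sum_{y\in B_b}|G_{xy}|^2\le\nu'n,\qquad\ell\sqrt\nu+\ell\nu'=o(1).
\end{equation}

\subsection{Step 1: The initial estimate}

We first derive an equation for $\sK$ that is valid at all times. By \eqref{ito},
\begin{equation}\label{Keq}
\dd\sK=(\sK S_t\sK+\mathcal Y)\,\dd t+\dd\mathsf M ,
\end{equation}
where $\mathcal Y$ is the sum of the matrix $((G\cW G)_{xy}G_{yx})_{x,y}$ and its transpose.

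Suppose that $\|G\|\le C/\rho$, that the rows and columns of $G$ have squared norms at most $C/\rho$, and that $\sum_\alpha(S_t)_{\alpha\beta}(|G_{x\alpha}|^2+|G_{\alpha x}|^2)\le C\nu'$ for all $x,\beta$. Then Schur's test gives $\|\mathcal Y\|\le C\|\cW\|\rho^{-2}$. For a vector $h$,
\[
(\dd\mathsf M\,h)_x=-(G\,\dd H\,G\diag(h)G)_{xx}-(G\diag(h)G\,\dd H\,G)_{xx}.
\]
The variance rates of these entries sum to at most $C\nu'\|G\diag(h)G\|_{\HS}^2\le C\nu'\rho^{-3}\|h\|^2$. Since $\mathsf M$ is symmetric, we obtain
\begin{equation}\label{Kerr}
\|\mathcal Y\|\le C\|\cW\|\rho^{-2},\qquad\mathsf M\text{ has variance rate at most }C\nu'\rho^{-3}.
\end{equation}

\begin{lemma}[Initial estimate]\label{initial}
W.h.p., $\Lambda_{t_0}\le C\sqrt{\ell/n}$. If $\eta<\theta$, then w.h.p. also $\|\sK_{t_0}\|\le C_0$ and $\cE_{t_0}\ge C_1^{-1}\Delta$. The constant $C_0$ does not depend on $\theta$.
\end{lemma}

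\begin{proof}
For $t\le t_0$ we have $\Gamma\equiv\rho\ge c\theta$, so $\|G\|\le C$. In \eqref{ito}, each entry has variance rate at most $C/n$ and drift at most $C\Lambda$. Gronwall's inequality and \eqref{mbound} give $\sup_{t\le t_0}\Lambda_t\le C\sqrt{\ell/n}$.

Now let $\eta<\theta$. Since $S_1$ is positive semidefinite,
\[
t_0S_0=(S-\theta_0S_1)+(\theta_0-\theta)S_1\ge-(1-\theta_0).
\]
So the spectrum of $tS_0$ lies in $[-1+\theta_0,1]$ for $t\le t_0$. On this interval $|1-m^2\lambda|\ge c$, because $|m|\le1$ and $\im m\ge c$. Thus $\bar\sK_t:=m^2(1-m^2tS_0)^{-1}$ is bounded independently of $\theta$. It solves $\dd\bar\sK=\bar\sK S_0\bar\sK\,\dd t$, with $\bar\sK_0=\sK_0$.

We have $\|\sK\|\le C$, and \eqref{Kerr} holds with $1/n$ in place of $\nu'$. Gronwall's inequality applied to \eqref{Keq} gives $\|\sK_{t_0}-\bar\sK_{t_0}\|\le C\sqrt{\ell/n}=o(1)$.

Finally, at time $t_0$,
\[
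Q_{ab}\ge n^{-2}\sum_{x\in B_a\cap B_b}|G_{xx}|^2\ge\tfrac12|m|^2(\sB^\top\sB)_{ab}.
\]
Hence $\cE_{t_0}\ge\frac12\rho_{t_0}^2|m|^2\Delta$, and $\rho_{t_0}\ge\theta\bar u$.
\end{proof}

We choose $\theta\le\e_0/(16C_0)$, and take $C_1$ from the lemma. At time $t_0$ we also have $\fm\le C$ and $\|T^X\|^2\le\|T^X\|_1\|T^X\|_\infty\le C/n$. So w.h.p. (B1)--(B5) are strict at $t_0$, provided that $C_T$ and $C_\delta$ are large.

\subsection{Step 2: The entrywise square}

The hypotheses of \eqref{Kerr} follow from \eqref{c2} and \eqref{c4}. We integrate \eqref{Keq}, using (B1) for the quadratic term, and \eqref{mbound} and \eqref{c1} for the others. W.h.p.,
\[
\rho\|\sK\|\le2\theta C_0+\e_0^2/\bar u+C\sqrt{\ell\nu'}+C\sqrt\ell\,\Psi\le\e_0/2 .
\]
This improves (B1).

\subsection{Step 3: The effective resistance}

\begin{lemma}[Evolution of the Ward Laplacian]\label{Lflow}
On $[t_0,\tau]$,
\[
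\dd\cL=(-\cL\Gamma^{-2}\cL+\mathcal T)\,\dd t+\sum_e\cN_e\,\dd\beta_e,\qquad e=(k,i).
\]
The matrices $\mathcal T$, $\cN_e$ and their transposes annihilate constants. With $\gamma:=\nu+\rho^{1/2}/n$, all real $f,h$ satisfy
\begin{align}
|\langle f,\mathcal Th\rangle|&\le C\rho^{-1}\|w\|_\infty\sqrt{\cE(f)\cE(h)},\label{Tb}\\
\sum_e\big[\cR(\cN_ef)+\cR(\cN_e^\top f)\big]&\le C\rho^{-1}\gamma\,\cE(f).\label{Nb}
\end{align}
\end{lemma}

\begin{proof}
Regard $\cL$ as a function of $(H,\zeta)$, and recall that $\dot\zeta=-g+w$. If $w$ is omitted, then $G$ has no drift by \eqref{ito}, $Q$ has drift $Q^2$, and $\dot\Gamma=-u$. The resulting drift of $\cL$ is
\[
-u^2+uQ\Gamma+\Gamma Qu-\Gamma Q^2\Gamma=-\cL\Gamma^{-2}\cL .
\]
The matrix $\mathcal T$ is the derivative of $\cL$ in $\zeta$ in the direction $w$. The matrix $\cN_{k,i}$ is its derivative in $H$ in the direction $V_{k,i}/n$. Identity \eqref{ward} holds for every $(H,\zeta)$. Hence all such derivatives, and their transposes, annihilate constants.

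Put $F_f:=n^{-1}\sum_b\Gamma_bf_b\Pi_b$, so that
\[
\langle f,\cL h\rangle=\im\tr(F_{fh}G)-\tr(F_fGF_hG^*).
\]
Fix $k$, and let $\partial$ be one of two derivatives:
\begin{itemize}
\item the derivative in $H$ along $V_{k,i}/n$, for which $\partial G=GYG$ with $Y=-V_{k,i}/n$;
\item the derivative in $\zeta_k$ along $w_k$, for which $\partial G=GYG$ with $Y=w_k\Pi_k/n$.
\end{itemize}
Subtracting a constant, we may assume that $f_k=0$. For the second derivative we also assume that $h_k=0$. Then $F_f$, $F_h$ and $F_{fh}$ do not vary, and $\langle f,\partial\cL\,h\rangle=\sum_b\xi_bh_b$, where
\[
\xi_b=\frac{\Gamma_b}n\re\tr\big(Y\,\Pi_kG\Pi_b\,D_b\big),\qquad D_b:=-\Pi_b(\ii f_bG+2G^*F_fG)\Pi_k .
\]

Define the local energy $\cE_k(f):=\sum_b\Gamma_b(Q_{kb}+Q_{bk})(f_b-f_k)^2$. Then $\sum_k\Gamma_k\cE_k(f)=4\cE(f)$. We have $\|\hat\Gamma^{1/2}G\hat\Gamma^{1/2}\|\le1$, and $F_f^2\le\hat\Gamma F_{f^2}$ by the Cauchy--Schwarz inequality. Therefore
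\[
\sum_b\frac{\Gamma_b}{n^2}\|\Pi_bG^*F_fG\Pi_k\|_{\HS}^2=\frac1n\|\hat\Gamma^{1/2}G^*F_fG\Pi_k\|_{\HS}^2\le\frac1n\tr(\Pi_kG^*F_{f^2}G)=\sum_b\Gamma_bQ_{bk}f_b^2 .
\]
Hence the numbers $d_b:=\sqrt{\Gamma_b}\,\|D_b\|_{\HS}/n$ satisfy $\sum_bd_b^2\le9\cE_k(f)$.

For the derivative in $\zeta_k$ we get $|\xi_b|\le|w_k|\sqrt{\Gamma_bQ_{kb}}\,d_b$. Thus
\[
|\langle f,\partial\cL\,h\rangle|\le3|w_k|\sqrt{\cE_k(f)\cE_k(h)},
\]
and summing over $k$ proves \eqref{Tb}.

For the derivative in $H$ we have $\xi=\cN_{k,i}^\top f$. Orthonormality of the $V_{k,i}$ and \eqref{c4} give
\[
\sum_i\xi_b^2\le\Gamma_b\,n^{-2}\|\Pi_kG\Pi_b\|^2d_b^2\le\Gamma_b\min(\nu,Q_{kb})\,d_b^2 .
\]
Using Minkowski's inequality and \eqref{ward} for the second bound, we obtain
\[
\sum_i\|\xi\|^2\le C\rho\nu\,\cE_k(f),\qquad\sum_i\|\xi\|_1^2\le\Big(\sum_b\sqrt{\Gamma_bQ_{kb}}\,d_b\Big)^2\le9u_k\cE_k(f).
\]
Split the spectrum of $\Delta$ at $\lambda_*\rho$, and apply Lemma \ref{cover}(iii) on dyadic intervals below this value. Since $d\ge3$, the dyadic sum converges and gives
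\[
\cR(\xi)\le C\rho^{-1}\|\xi\|^2+Cn^{-1}\rho^{1/2}\|\xi\|_1^2 .
\]
Summing over $i$ and $k$ proves \eqref{Nb} for $\cN_e^\top$. The bound for $\cN_e$ follows by transposition.
\end{proof}

Let $R$ denote either $\cE^{-1}$ or $\cL^{-1}$. In the first case we replace $\mathcal T$ and $\cN_e$ by their symmetric parts, which obey the same bounds. In both cases $\|\cE^{1/2}R\,\cE^{1/2}\|\le1$, because $\cE$ is the symmetric part of $\cL$. Also $\cE^{-1}\le2\cR$ by (B2). It\^o's formula gives
\[
\dd R=\Big(\mathcal C-R\mathcal TR+\sum_eR\cN_eR\cN_eR\Big)\dd t-\sum_eR\cN_eR\,\dd\beta_e .
\]
For $R=\cL^{-1}$, the term $\mathcal C$ is the compression of $\Gamma^{-2}$ to $\mathbf 1^\perp$. For $R=\cE^{-1}$, it is at most this compression. Indeed, with $\mathcal A:=\cL-\cE$, the symmetric part of $\cL\Gamma^{-2}\cL$ equals $\cE\Gamma^{-2}\cE-\mathcal A^\top\Gamma^{-2}\mathcal A$.

Fix $t$, and multiply the equation at earlier times by $\cR_{t^+}^{-1/2}$ on both sides. Recall that $\cR$ is increasing. By \eqref{Tb} and \eqref{Nb}, the other two drift terms then have norm at most $C\rho^{-1}(\|w\|_\infty+\gamma)$, and the martingale has variance rate at most $C\rho^{-1}\gamma$. Moreover,
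\[
\ell\int\gamma\,\dd r\le C(\ell^2\nu+\ell/n)=o(1).
\]
By \eqref{mbound} and \eqref{c1}, these three terms contribute $o(\cR_t)$ w.h.p. Since $\Gamma=(1+o(1))\rho$, we conclude that
\begin{equation}\label{Rres}
\cL_t^{-1}=\cL_{t_0}^{-1}+\bar u^{-1}(\rho_t^{-1}-\rho_{t_0}^{-1})+o(\cR_t),\qquad\cE_t^{-1}\le(1+o(1))\cR_t .
\end{equation}
This improves (B2).

\subsection{Step 4: Spreading of the rows}

Fix $X\in\mathcal X$ and write $T=T^X$. By \eqref{ito},
\[
\dd T_b=\big((TQ)_b+y_b\big)\dd t+\dd M_b,\qquad|y_b|\le2\sqrt{T_bY_b},\qquad Y_b:=\frac{\|\Pi_XG\hat wG\Pi_b\|_{\HS}^2}{|X|\,n},
\]
where
\[
\sum_bf_b\,\dd M_b=-\frac2{|X|}\re\tr(\dd H\,G\hat fG^*\Pi_XG).
\]
By \eqref{qv} and the submultiplicativity of the Hilbert--Schmidt norm, $M_b$ has variance rate at most $4T_b(TQ)_b$. Hence
\begin{equation}\label{Teq}
\dd\|T\|^2\le\big(6\langle T,QT\rangle+2\langle T,y\rangle\big)\dd t+2\langle T,\dd M\rangle .
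\end{equation}
We bound the three terms in turn.

\medskip\noindent{\bf The main term.}
Let $\lambda_0:=C_1\bar u\rho/\e_0$ and $f:=T/\Gamma$. By (B2),
\[
\cE\ge(1-2\e_0)\bar u\rho\,(1-P_{[0,\lambda_0]}).
\]
Since $\langle T,QT\rangle=\sum_a\Gamma_au_af_a^2-\cE(f)$, it follows that
\[
\langle T,QT\rangle\le\bar u\rho\big[(2\e_0+o(1))\|f\|^2+\langle f,P_{[0,\lambda_0]}f\rangle\big].
\]
If $\lambda_0\le\lambda_*$, the entries of $P_{[0,\lambda_0]}$ are at most $C\rho^{3/2}/n+1/N=O(\rho\Phi)$. Also $\|f\|_1\le C\rho^{-2}$. Therefore
\begin{equation}\label{main}
\langle T,QT\rangle\le3\e_0\bar u\rho^{-1}\|T\|^2+C\rho^{-2}\Phi .
\end{equation}
If $\lambda_0>\lambda_*$, then $\rho\ge c$, and \eqref{main} follows from $Q_{ab}\le\|G\|^2/n$. The constant in \eqref{main} does not depend on $C_T$, $C_\delta$ or $C_{\fm}$.

\medskip\noindent{\bf The term containing $w$.}
By \eqref{c2} and \eqref{c4}, $\|G\Pi_b\|^2\le2n\sqrt\nu/\rho$. Hence
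\[
\|Y\|_1\le C\|w\|_\infty^2\rho^{-3},\qquad\|Y\|_\infty\le C\sqrt\nu\,\|w\|_\infty^2\rho^{-2}.
\]
H\"older's inequality, (B3), (B4) and \eqref{params} now give
\[
|\langle T,y\rangle|\le2\|T\|^{3/2}\|Y\|^{1/2}\le C\rho^{-2}\Phi^{3/4}\nu^{1/8}\|w\|_\infty\le C\rho^{-2}\Phi\,\big(\ell\sqrt\nu\cdot\ell\Psi^2\big)^{1/4}=o(\rho^{-2}\Phi).
\]

\medskip\noindent{\bf The martingale.}
Let $\sigma(f)^2$ be the variance rate of $\sum_bf_b\,\dd M_b$. Then $\sigma$ is a seminorm, and we have two bounds for it. First, (B3) and \eqref{c3} give $(TQ)_b\le C\Phi/\rho$, so
\[
\sigma(f)\le C(\Phi/\rho)^{1/2}\sum_b|f_b|\sqrt{T_b}.
\]
Second, \eqref{qv} and \eqref{c4} give
\[
\sigma(f)^2\le\frac{4\nu}{|X|}\|G\hat fG^*\Pi_X\|_{\HS}^2\le C\nu\rho^{-2}\sum_bf_b^2T_b .
\]
Let $\alpha:=\Phi/\sqrt\nu$. Apply the first bound to $T\mathbf 1_{T>\alpha}$ and the second to $T\mathbf 1_{T\le\alpha}$. This yields
\[
\sigma(T)\le C(\Phi/\rho)^{3/2}\alpha^{-1/2}+C\rho^{-1}(\nu\alpha\Phi/\rho)^{1/2}\le C\nu^{1/4}\Phi\rho^{-3/2}.
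\]

\medskip
Put $J:=\rho\|T\|^2$. Since $18\e_0\le1/4$, inequality \eqref{Teq} becomes
\[
\dd J\le\big(-\tfrac34J+(C+o(1))\Phi\big)\dd r+\dd M',
\]
with $C$ as in \eqref{main} up to a fixed factor. The martingale $M'$ has variance rate $O(\sqrt\nu\,\Phi^2)$ in the time $r$. Multiply by $e^{3r/4}$ and integrate, using $\Phi(r')\le e^{(r-r')/2}\Phi(r)$. By \eqref{mbound}, the martingale contributes $O((\ell\sqrt\nu)^{1/2}\Phi)=o(\Phi)$ to $J$.

Thus w.h.p. $J\le C'\Phi$, where $C'$ does not depend on $C_T$, $C_\delta$ or $C_{\fm}$. Choosing $C_T\ge2C'$ improves (B3).

\subsection{Step 5: Stability of the control}

Let $\delta:=g-\mu$. Equations \eqref{ito} and \eqref{defw} give
\[
\dd\delta=(A\delta-\delta)\,\dd r+\dd M,\qquad A:=\bar u^{-1}\big(\rho+(1-t)\bar u\big)\sB^\top\sK\sB .
\]
By \eqref{qv} and \eqref{c3}, $M_a$ has variance rate at most $\bar u^{-1}\rho\sum_bQ_{ab}Q_{ba}\le C\Phi$ in the time $r$. Hence
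\begin{equation}\label{duhamel}
\delta(r)=\delta^0(r)+\int_0^re^{-(r-r_1)}A(r_1)\delta(r_1)\,\dd r_1,\qquad\delta^0(r):=e^{-r}\Big(\delta(0)+\int_0^re^{r'}\dd M\Big).
\end{equation}
By Lemma \ref{initial} and \eqref{mbound}, $\|\delta^0\|_\infty\le C\sqrt{\ell\Phi}$ w.h.p.

The matrix $A$ is small on $\ell^2$, but we do not know this on $\ell^\infty$. The next lemma shows that long products are small on $\ell^\infty$ as well.

\begin{lemma}\label{products}
On the event of Lemma \ref{comm}(i), for all $j\ge1$ and $r_1\ge\dots\ge r_j$,
\[
\|A(r_1)\cdots A(r_j)\|_{\ell^\infty\to\ell^\infty}\le C\,4^{-j}\,\omega(r_1)/\sqrt{\Phi(r_1)} .
\]
\end{lemma}

\begin{proof}
We have $|A_{ab}|\le2\bar u^{-1}\rho\sqrt{Q_{ab}Q_{ba}}$. So (B1), \eqref{ward} and \eqref{c3} give
\[
\|A\|\le\e,\qquad\sum_b|A_{ab}|\le3,\qquad\sum_b|A_{ab}|^2\le C\rho\Phi .
\]
The identity $[G,\phi_x]=G[\phi_x,H]G$ and \eqref{c2} give $\sum_y|G_{xy}|^2|x-y|^2\le CW^2\rho^{-3}$. By the Cauchy--Schwarz inequality,
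\[
\sum_b|A_{ab}||a-b|\le CW/\rho .
\]

Let $v$ be the $a$-th row of the product. From now on $\rho$, $\Phi$ and $\omega$ are evaluated at $r_1$. Since $\rho(r_i)\ge\rho$ for all $i$,
\[
\|v\|\le C\e^{j-1}\sqrt{\rho\Phi},\qquad\|v\|_1\le3^j,\qquad\sum_b|v_b||a-b|\le Cj3^jW/\rho .
\]

If $\rho^{3/2}\le n/N$, then $N\rho\Phi\le2$, and $\|v\|_1\le\sqrt N\|v\|\le C\e^{j-1}$. This suffices, because $\omega^2\ge\Phi$.

Otherwise $\Phi\le2\rho^{1/2}/n$, and so $\omega/\sqrt\Phi\ge\rho^{-1/8}/2$. Split $\|v\|_1$ at $|a-b|=24^jW/\rho$. Markov's inequality outside and the Cauchy--Schwarz inequality inside give
\[
\|v\|_1\le C4^{-j}+C(24^{d/2}\e)^j\rho^{-d/2}.
\]
Combine this with $\|v\|_1\le3^j$, using $\min(x,y)\le x^{1-\beta}y^\beta$ with $\beta=1/(4d)$. By the choice of $\e_0$, we get $\|v\|_1\le C4^{-j}\rho^{-1/8}$.
\end{proof}

We now iterate \eqref{duhamel}. The $j$-th term of the resulting series is bounded in $\ell^\infty$ by
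\[
C4^{-j}\sqrt\ell\int_{r\ge r_1\ge\dots\ge r_j\ge0}e^{-(r-r_j)}\,\omega(r_1)\sqrt{\Phi(r_j)/\Phi(r_1)}\;\dd r_1\cdots\dd r_j .
\]
The integrand is at most $e^{-3(r-r_j)/4}\omega(r)$, so the integral is at most $(4/3)^j\omega(r)$. Summing over $j$ gives $\|\delta\|_\infty\le C\sqrt\ell\,\omega$ w.h.p. This constant depends on $C_T$, but not on $C_\delta$ or $C_{\fm}$. A large $C_\delta$ therefore improves (B4).

\subsection{Step 6: The entries of the resolvent}

By \eqref{c2}, $|(G\hat wG)_{xy}|\le4\|w\|_\infty/\rho$. So by \eqref{c1}, the drift changes each entry of $G$ by at most $C\sqrt\ell\,\Psi$.

\medskip\noindent{\bf Case I.}
By \eqref{qv} and (B3), each entry of $G$ has variance rate at most $C_T\Phi/\rho$. Together with \eqref{params} and Lemma \ref{initial}, this gives w.h.p.
\begin{equation}\label{LI}
\Lambda\le C\sqrt\ell\,\Psi\le C\ell^{-3/2}.
\end{equation}
This improves (B5).

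\medskip\noindent{\bf Case II.}
We have $\|\Pi_aG\hat wG\Pi_b\|\le2\fm_*\|w\|_\infty/\rho$. So the drift changes the block $\Pi_aG\Pi_b$ by $o(\fm_*)$. Let $M$ be the martingale part of this block.

For unit vectors $v\in\C^{B_a}$ and $v'\in\C^{B_b}$, put $x_k:=\|\Pi_kG^*v\|^2$ and $x_k':=\|\Pi_kGv'\|^2$. By (B5) and \eqref{c2},
\[
x_k\le\min(\fm_*^2,n^2Q_{ak}),\qquad x_k'\le\min(\fm_*^2,n^2Q_{kb}),\qquad\|x\|_1,\ \|x'\|_1\le2n\fm_*/\rho .
\]
Using \eqref{c3}, we obtain
\begin{align*}
\sum_e\|M_e^*v\|^2&=\sum_kx_kQ_{kb}\le C\rho^{-1}\fm_*^{3/2}\sqrt{n\Phi},\\
\sum_e|\langle v,M_ev'\rangle|^2&=n^{-2}\sum_kx_kx_k'\le C\rho^{-1}\min(\fm_*^3/n,\ n^2\Phi).
\end{align*}
The first bound also holds for $\sum_e\|M_ev'\|^2$. We integrate in time. In the minimum we use the first term for $\rho\ge n^{-4}$ and the second for $\rho<n^{-4}$. Since $N\eta\ge n^3$, this gives
\[
\int\sigma^2\,\dd t\le C\fm_*^{3/2},\qquad\int\varsigma^2\,\dd t\le C\,\frac{\fm_*^3\log n}n,
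\]
with $C$ independent of $C_{\fm}$.

The blocks have size $n\times n$, so Lemma \ref{mart} gives w.h.p.
\[
\|M\|\le C\fm_*^{3/4}\sqrt{\log n}+C\big(\ell\,\fm_*^3\log n/n\big)^{1/2}.
\]
The first term is at most $\fm_*/4$ if $C_{\fm}$ is large. The second is $O(\sqrt{\ell/n}\,(\log n)^{7/2})$, which is $o(1)$ by \eqref{band}. Hence $\fm\le\fm_*/2$.

A single entry of $M$ has variance rate at most $\varsigma^2$. Therefore, w.h.p.,
\begin{equation}\label{LII}
\Lambda\le C(\log\ell)^{7/2}\sqrt\ell\,\Psi=o(1).
\end{equation}
This improves (B5).

\begin{proof}[Proof of Theorem \ref{key}]
If $\eta\ge\theta$, apply Lemma \ref{initial}. Otherwise Steps 1--6 show that $\tau=1$ w.h.p. Part (i) is then \eqref{LI} or \eqref{LII}. Part (ii) follows from Lemma \ref{initial} and \eqref{Rres}.
\end{proof}

\section{Proof of the main results}\label{sec4}

\begin{proof}[Proof of Theorems \ref{deloc} and \ref{locallaw}]
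Apply Theorem \ref{key}(i) on a grid of mesh $N^{-10}$ in $\mathbf D$. Both $G$ and $m$ are $N^2$-Lipschitz on $\mathbf D$, so Theorem \ref{locallaw} follows.

In particular, $\im G_{xx}\le2$ on $\mathbf D$. With $\eta=\ell^{12}/N$ and $|\lambda_k|\le2-\kappa$, the spectral theorem gives
\[
|\psi_k(x)|^2\le\eta\im G_{xx}(\lambda_k+\ii\eta)\le2\eta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{fail}]
Let $K:=(\ell/W^d)^{1/4}$, which tends to infinity. Since $s_{xx}\ge c_SW^{-d}$,
\[
\mathbb P(|h_{xx}|\ge K)\ge c\,e^{-CK^2W^d}=N^{-o(1)}.
\]
So with probability tending to one, some $x$ has $|h_{xx}|\ge K$. Take the first such $x$ in a fixed order. The off-diagonal entries are independent of the diagonal. Hence $\sum_{y\ne x}|h_{xy}|^2\le K$ with conditional probability at least $1-1/K$.

For $z=E+\ii$ we have $\|G\|\le1$ and $(h_{xx}-z)G_{xx}=1-\sum_{y\ne x}h_{xy}G_{yx}$. Thus $|G_{xx}|\le(1+\sqrt K)/(K-|z|)\to0$.
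\end{proof}

\begin{proof}[Proof of Theorem \ref{diffusion}]
Fix $z\in\mathbf D$ with $\eta\le\theta\bar u/2$. We first show that w.h.p., for all real $f,h$,
\begin{equation}\label{sector}
|\langle f,\cL_{t_0}h\rangle|\le C\sqrt{\Delta(f)\Delta(h)} .
\end{equation}
At time $t_0$ we have $\Gamma\equiv\rho\ge c$ and $G=\varphi(H_{t_0})$, where $\varphi(\lambda)=(\lambda-z-\theta m)^{-1}$. Write matrix elements in an eigenbasis of $H_{t_0}$, with eigenvalues $\lambda_i$. Then
\[
\langle f,\cL h\rangle=\rho\tr\big((\widehat{fh}-\hat f\hat h)\im G\big)+\rho^2\sum_{i,j}\hat f_{ij}\hat h_{ji}\,\overline{\varphi(\lambda_i)}\big(\varphi(\lambda_i)-\varphi(\lambda_j)\big).
\]
The diagonal entries of $\widehat{fh}-\hat f\hat h$ are covariances, and $\tr(\widehat{f^2}-\hat f^2)=\Delta(f)$. So the first term satisfies \eqref{sector} by the Cauchy--Schwarz inequality.

For the second term, let $\chi'=\bar\varphi\varphi'$. Taylor's formula gives
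\[
\overline{\varphi(\lambda_i)}\big(\varphi(\lambda_i)-\varphi(\lambda_j)\big)=\chi(\lambda_i)-\chi(\lambda_j)+O(|\lambda_i-\lambda_j|^2).
\]
The terms containing $\chi$ sum to $\tr(\chi(H_{t_0})[\hat f,\hat h])=0$. The remainder is at most $C\|[H_{t_0},\hat f]\|_{\HS}\|[H_{t_0},\hat h]\|_{\HS}$. Lemma \ref{comm}(ii) now gives \eqref{sector}.

Let $v=\cL_{t_0}f$ with $f\in\mathbf 1^\perp$. By Theorem \ref{key}(ii) and \eqref{sector},
\[
\langle v,\cL_{t_0}^{-1}v\rangle=\cE_{t_0}(f)\ge C_1^{-1}\Delta(f)\ge c\,\Delta^{-1}(v).
\]
Since $\eta\le\rho_{t_0}/2$, equation \eqref{conserved} shows that the symmetric part of $\cR_1^{-1/2}\cL_1^{-1}\cR_1^{-1/2}$ is at least $c$. The inverse of this operator is therefore bounded. Together with Theorem \ref{key}(ii), this gives
\[
\tfrac12\cR_1^{-1}\le\cE_1\le C\cR_1^{-1}\qquad\text{on }\mathbf 1^\perp .
\]

Let $p\ne0$ and $W|p|\le1$. Under (a), the plane wave $e_p(x)=e^{\ii p\cdot x}$ is an eigenvector of $\Delta$ with eigenvalue comparable to $W^2|p|^2$; see the proof of Lemma \ref{cover}. Since $\Gamma\equiv\eta$ at $t=1$,
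\[
\frac\eta{2N}\sum_{a,b}Q_{ab}|e_p(a)-e_p(b)|^2=\frac{\cE_1(e_p)}{N\eta}\asymp\frac{W^2|p|^2}{\eta+W^2|p|^2}.
\]
Now write $Q_{ab}=\sum_{x,y}\sB_{xa}|G_{xy}|^2\sB_{yb}$, and replace $e_p(a)-e_p(b)$ by $e_p(x)-e_p(y)$. This turns the left-hand side into the sum in the theorem. Since $\frac\eta N\sum_{x,y}|G_{xy}|^2\le2$, its square root changes by at most $CW|p|$. This error can be absorbed when $\eta+W^2|p|^2$ is below a small constant. The grid argument used above makes the estimate uniform in $z$.
\end{proof}

\appendix
\section{Proofs of some auxiliary estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{cover}]
Under (a), let $W_1:=\lfloor c_SW\rfloor$, $n:=W_1^d$ and $B_a:=a+\{0,\dots,W_1-1\}^d$. The plane waves diagonalize both $S_1$ and $\sB^\top\sB$, with eigenvalues
\[
\prod_{j=1}^d\Big(\frac{\sin(W_1p_j/2)}{W_1\sin(p_j/2)}\Big)^2=1-\lambda(p),\qquad\lambda(p)\asymp\min(1,W^2|p|^2),\quad p\in(-\pi,\pi]^d .
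\]

Under (b), write $W^d=n_1+\dots+n_d$ with all $n_j\asymp W^d$. In each cube assign the direction $j$ to $n_j$ of the sites. For a site $a$ with direction $j$, let $B_a$ be the union of its cube and the next cube in direction $j$. Thus $n=2W^d$. The matrix $S_1$ annihilates functions with mean zero on every cube. On the plane wave with momentum $k$ on the lattice of cubes, it has eigenvalue $1-\sum_jn_jW^{-d}\sin^2(k_j/2)$.

In both cases (i) is clear. Part (ii) holds because $(S_1)_{xy}\le1/n$, and $(S_1)_{xy}$ vanishes unless $s_{xy}\ge c_SW^{-d}$.

The formulas for the eigenvalues show that $0$ is a simple eigenvalue of $1-S_1$. For $\lambda\le\lambda_*$ there are at most $C\lambda^{d/2}N/n$ eigenvalues in $(0,\lambda]$, and their unit eigenvectors $\phi$ can be chosen with constant modulus $N^{-1/2}$. The corresponding unit eigenvectors of $\Delta$ are $\sB^\top\phi/\|\sB^\top\phi\|$, and their entries are bounded by $\sqrt{2/N}$. This proves (iii).
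\end{proof}

\begin{proof}[Proof of Lemma \ref{mart}]
Let $X=\left(\begin{smallmatrix}0&M\\M^*&0\end{smallmatrix}\right)$, and define $X_e$ from $M_e$ in the same way. For $\alpha>0$ put
\[
F:=\alpha^{-1}\log\tr e^{\alpha X},\qquad\varpi:=e^{\alpha X}/\tr e^{\alpha X}.
\]
Then $F\ge\|M\|$ and $F_0=\alpha^{-1}\log(k+k')$. For Hermitian $A,B$ and $0\le s\le1$, the weighted arithmetic--geometric mean inequality in an eigenbasis of $A$ gives $\tr(e^{sA}Be^{(1-s)A}B)\le\tr(e^AB^2)$. Hence the drift of $F$ is at most
\[
\frac\alpha2\sum_e\tr(\varpi X_e^2)\le\frac\alpha2\sigma^2 .
\]
By convexity, the variance rate of $F$ satisfies
\[
\sum_e(\tr\varpi X_e)^2\le\max_{\|\phi\|=1}\sum_e\langle\phi,X_e\phi\rangle^2\le\varsigma^2 .
\]
Apply the exponential inequality for continuous real martingales, and optimize over $\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{comm}]
(i) Let $X$ be a real $N\times N$ matrix with independent entries $X_{ij}\sim\mathcal N(0,b_{ij}^2)$. Theorem 3.1 of \cite{BvH} gives
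\begin{equation}\label{BvH}
\E\|X\|\le C\Big[\max_i\Big(\sum_jb_{ij}^2\Big)^{1/2}+\max_j\Big(\sum_ib_{ij}^2\Big)^{1/2}+\max_{i,j}|b_{ij}|\sqrt{\log N}\Big].
\end{equation}
Apply this to the real and imaginary parts of the upper triangle of $[\phi_x,H_1]$. Their entries have variances at most $s_{yy'}|y-y'|^2$. These are bounded by $CW^{2-d}$ and have row sums at most $CW^2$. Since $W^d\ge\ell$, \eqref{BvH} and Gaussian concentration give $\|[\phi_x,H_1]\|\le CW$ w.h.p. L\'evy's maximal inequality extends the bound to all $t\le1$, and we take a union bound over $x$.

(ii) Partition the torus into a grid of boxes $I_i$ with sides between $W_1/8$ and $W_1/4$. Since $n\ge\ell$, Bernstein's inequality gives, w.h.p. and for all $i,j$,
\[
\sum_{x\in I_i,\,y\in I_j}|(H_{t_0})_{xy}|^2\le Cn(1+|i-j|)^{-d-3}.
\]
Put
\[
q_i:=n^{-1}\sum_{a\in I_i}\ \sum_{b:\,|b-a|\le W_1/2}(f_a-f_b)^2 .
\]
We have $(\sB^\top\sB)_{ab}\ge2^{-d}/n$ for $|a-b|\le W_1/2$, and so $\sum_iq_i\le C\Delta(f)$. Let $\bar f_i$ be the mean of $f$ on $I_i$. Jensen's inequality gives $\sum_{a\in I_i}(f_a-\bar f_i)^2\le Cq_i$, and $n(\bar f_i-\bar f_j)^2\le Cq_i$ for adjacent boxes. Hence, for $x\in I_i$ and $y\in I_j$,
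\[
n\big((\sB f)_x-(\sB f)_y\big)^2\le C(1+|i-j|)\sum_kq_k ,
\]
where $k$ runs over the boxes within a bounded distance of a shortest path from $i$ to $j$. Choose these paths covariantly under translations of the grid. For a fixed difference $j-i$, each $k$ then occurs at most $C(1+|i-j|)$ times. Therefore
\[
\|[H_{t_0},\hat f]\|_{\HS}^2\le C\sum_{l\in\Z^d}(1+|l|)^{-d-1}\sum_kq_k\le C\Delta(f).\qedhere
\]
\end{proof}

\end{document}
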